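\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,times,geometry,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{defin}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title{The phase transition of the interchange and quantum Heisenberg models on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the interchange process with a weight $\theta>0$ per cycle on a random $d$-regular graph. The case $\theta=2$ is the quantum Heisenberg ferromagnet. For every $\theta$ and every large enough fixed degree, we prove that there is a single critical time: before it almost all vertices lie in cycles of bounded length, and at every later time there are macroscopic cycles. We determine this time exactly, as well as the free energy and the density of macroscopic cycles on both sides of it. The transition is continuous if $\theta\leq 2$ and of first order if $\theta>2$. The Heisenberg model has a unique Curie temperature, with critical exponents $\beta=1/2$, $\gamma=1$ and $\delta=3$.
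\end{abstract}

\section{Introduction and statement of the results}

The interchange process \cite{Harris} is obtained by composing random transpositions along the edges of a graph. T\'oth \cite{Toth} showed that giving each cycle a weight $2$ turns it into the quantum Heisenberg ferromagnet, with long cycles playing the role of magnetic order. One expects a single critical time, with short cycles before it and long cycles after it (see conjecture 1 of \cite{AlonKozma}). No general monotonicity in time is known for these models, so the existence of such a time does not follow from the existence of the two phases.

The complete graph is well understood, see \cite{Schramm} for the interchange process and \cite{Bjornberg} for integer weights. Macroscopic cycles are also known on the Hamming graph \cite{AKM}. On regular trees, the unweighted process has infinite cycles \cite{Angel} and, for large degree, a sharp transition \cite{Hammond,BELR}. With weights, the transition on trees was located to second order in $1/d$ in \cite{BU}. On $\mathbb Z^d$, infinite cycles at large times were found for $d\geq5$ in \cite{ElboimSly}, and spontaneous magnetization at low temperature for $d\geq 3$ in the recent preprint \cite{OpenAI}. Neither result reaches the critical point. On random regular graphs, Poudevigne-Auboiron \cite{Poudevigne} proved that macroscopic cycles have positive probability after an explicit time when the weight is an integer at least $2$. For other weights he obtained this on average over time. Klippel \cite{Klippel} extended his method to other loop models and other sparse random graphs. These are sufficient conditions, which leave open where the transition takes place, whether it is unique, and what its order is. We answer these three questions for all weights, when the degree is fixed and large.

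We now define the models. On a finite graph $(V,E)$ with $n$ vertices, let $X_t$ start from the identity and be multiplied, at rate $1$ for each edge, by the transposition of its endpoints. Let $N(X_t)$ be its number of cycles. For $\theta>0$ set
\[
Z_\theta(t):=\E\big(\theta^{N(X_t)}\big),\qquad
\Prob_{\theta,t}(A):=\frac{1}{Z_\theta(t)}\E\big(\theta^{N(X_t)}1_A\big).
\]
We write $Y_L$ for the proportion of vertices that lie in cycles of length greater than $L$. Only three properties of random regular graphs will be used.

\begin{defin}
A sequence $(G_n)$ of $d$-regular graphs with $n\to\infty$ vertices is \emph{good} if:
\begin{itemize}
\item[(G1)] for every $R$, all but $o(n)$ of the balls of radius $R$ are trees;
\item[(G2)] the adjacency matrix has norm at most $3\sqrt d$ on functions of mean zero;
\item[(G3)] for every $\epsilon>0$ there is $\eta>0$ such that, for large $n$, every set $S$ of at most $\eta n$ vertices spans at most $(1+\epsilon)|S|$ edges.
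\end{itemize}
\end{defin}

All limits in $n$ are taken along an arbitrary good sequence, with $d$ fixed. By lemma \ref{lem:good}, the results therefore hold with high probability for a uniform $d$-regular graph. The first one is the sharpness of the transition.

\begin{theo}\label{theo:sharp}
For every $\theta>0$ and $d\geq d_0(\theta)$ there is $t_c=t_c(\theta,d)\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] If $t<t_c$, then $\lim_{L\to\infty}\limsup_{n}\E_{\theta,t}(Y_L)=0$.
\item[(ii)] If $t>t_c$, then there is $c>0$ such that $\lim_{\eta\to0}\liminf_{n}\Prob_{\theta,t}(Y_{\eta n}\geq c)=1$.
\end{itemize}
As $d\to\infty$, the product $d\,t_c$ tends to $\theta$ if $\theta\leq2$ and to $2\frac{\theta-1}{\theta-2}\log(\theta-1)$ if $\theta>2$.
\end{theo}

The second one describes the transition.

\begin{theo}\label{theo:order}
Set $K>\theta>0$ and $d\geq d_0(\theta,K)$. For $0<t<K/d$ the limit $\varphi(t):=\lim_n\frac1n\log Z_\theta(t)$ exists, and it is analytic away from $t_c$. There is a function $m$, zero on $(0,t_c)$, positive and analytic on $(t_c,K/d)$, such that on both intervals
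\begin{equation}\label{eq:density}
\lim_{L\to\infty}\limsup_n\E_{\theta,t}|Y_L-m(t)|=\lim_{\eta\to0}\limsup_n\E_{\theta,t}|Y_{\eta n}-m(t)|=0 .
\end{equation}
Moreover, with $C=C(\theta,d)>0$, as $t\downarrow t_c$:
\begin{itemize}
\item[(i)] if $\theta<2$, then $m(t)\sim C(t-t_c)$;
\item[(ii)] if $\theta=2$, then $m(t)\sim C(t-t_c)^{1/2}$;
\item[(iii)] if $\theta>2$, then $m(t)\to C$.
\end{itemize}
For $\theta\leq2$ the function $\varphi'$ is continuous and \eqref{eq:density} also holds at $t_c$, with $m(t_c)=0$. For $\theta>2$ the function $\varphi'$ jumps at $t_c$.
\end{theo}

Exact equations for $t_c$, $m$ and $\varphi$ are given in section \ref{sec:proofs}. For $\theta>2$ the limit of $d\,t_c$ is smaller than $\theta$, whereas the threshold on trees found in \cite{BU} is asymptotic to $\theta/d$. So the critical time cannot in general be read from the model on trees with free boundary conditions.

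For the last result, put a spin $\frac12$ operator $\mathbf S_x$ at each vertex, let $\mathbf S=\sum_x\mathbf S_x$, and let $\langle\cdot\rangle_{t,h}$ be the state proportional to $\exp\big(2t\sum_{\{x,y\}\in E}\mathbf S_x\cdot\mathbf S_y+hS^{3}\big)$.

\begin{theo}\label{theo:quantum}
Set $\theta=2$, $d\geq d_0$ and $0<t\leq2t_c$. The long-range order parameter $n^{-2}\langle\mathbf S\cdot\mathbf S\rangle_{t,0}$ tends to $0$ if $t\leq t_c$ and has a positive lower limit if $t>t_c$. For $0<h\leq1$ the magnetization $m(t,h):=\lim_n\frac2n\langle S^3\rangle_{t,h}$ exists, and $m(t,0+)=m(t)$. There are $C_1,C_2>0$ such that
\[
m(t_c,h)\sim C_1h^{1/3}\quad(h\downarrow0),\qquad
\partial_hm(t,0+)\sim\frac{C_2}{t_c-t}\quad(t\uparrow t_c).
\]
Finally, $\varphi''$ has a finite positive jump at $t_c$.
\end{theo}

We do not compute $d_0$, and the case of small degrees remains open.

The proof is a rigorous form of the quantum cavity method of \cite{LSS,KRSZ}. After a small magnetic field is added, the law inside a ball given the outside is computed by a recursion on the tree. This recursion acts on an infinite-dimensional space. As in \cite{BELR}, we exploit the fact that few edges ring twice, and we show that the fixed points form an analytic surface (section \ref{sec:cavity}). Expansion forces the whole graph to be near a single fixed point. We then remove the field by a tilting argument (section \ref{sec:graph}), which relies on a uniform bound for cycles of intermediate length (section \ref{sec:long}). Convexity decides which fixed point is selected (section \ref{sec:proofs}). For the classical Ising and random cluster models, comparable results can be found in \cite{BGJ,DM,DMSS,BBC}, and we borrow from \cite{DM,DMS} the idea of computing the free energy by integration along paths on which the fixed point is known. The correlation inequalities used for those models are not available here.

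\section{Preliminary results for $d$-regular graphs}

\begin{lem}\label{lem:good}
For $d\geq3$ there are sets $\mathcal G_n$ of $d$-regular graphs on $n$ vertices, with uniform probability tending to $1$, such that every sequence $G_n\in\mathcal G_n$ is good.
\end{lem}
\begin{proof}
Each of the following holds with probability tending to $1$. For fixed $R$, at most $\sqrt n$ balls of radius $R$ contain a cycle, because the expected number of cycles of a given length is bounded \cite{Wormald}. The bound (G2) holds, by Friedman's theorem \cite{Friedman}. For fixed $\epsilon$ the bound (G3) holds, by section 2 of \cite{Poudevigne}. A diagonal argument in $R$ and $\epsilon$ concludes.
\end{proof}

We will need to know that a sparse graph has few branching points. Call a vertex an \emph{$R$-fork} if three non-backtracking walks of length $R$ leave it along three different edges.

\begin{lem}\label{lem:fork}
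A connected graph with $k\geq R$ vertices and at most $(1+\epsilon)k$ edges has at most $(2\epsilon+3/R)k$ vertices that are $R$-forks.
\end{lem}
\begin{proof}
Take a spanning tree. Replace each of the at most $\epsilon k+1$ other edges by two paths of $R$ new vertices, one hanging from each endpoint. This gives a tree with $k'\leq k+2R(\epsilon k+1)$ vertices, in which the original forks are still forks. Root it, and call a vertex heavy if it has at least $R$ descendants, itself included. Every fork has at least two heavy children. The heavy vertices form a subtree whose leaves have disjoint sets of descendants. This subtree has at most $k'/R$ leaves, so there are at most $k'/R\leq(2\epsilon+3/R)k$ forks.
\end{proof}

\section{Long cycles}\label{sec:long}

We use the usual graphical construction. Let $\omega$ be a Poisson process of intensity $t$ on $E\times(0,1)$. Its points are called \emph{links}. A particle moves upwards in $V\times\mathbb R/\mathbb Z$ and crosses every link it meets. One turn defines a permutation with the law of $X_t$, and each cycle corresponds to a closed trajectory $\gamma$, called a \emph{loop}. The \emph{length} of $\gamma$ is that of the cycle, which is the number of vertices that $\gamma$ occupies at any given time. Its \emph{trace} $S(\gamma)$ is the set of all the vertices it visits. Traces are connected and
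\begin{equation}\label{eq:traces}
\sum_\gamma|S(\gamma)|\leq n+2|\omega| .
\end{equation}
Adding or removing a link either merges two loops or splits one.

We say that a law on link configurations is \emph{$A$-tolerant} if its density with respect to the Poisson law changes by a factor in $[1/A,A]$ when a link is added. For instance $\Prob_{\theta,t}$ is $\Theta$-tolerant, where $\Theta:=\max(\theta,1/\theta)$. By the multivariate Mecke formula (theorem 4.4 of \cite{LastPenrose}), under an $A$-tolerant law and for $F\geq0$,
\begin{equation}\label{eq:mecke}
A^{-k}I\leq\E\sum_{l_1,\dots,l_k\in\omega\text{ distinct}}F(l_1,\dots,l_k,\omega)\leq A^kI,
\end{equation}
where $I:=t^k\int\E F(l_1,\dots,l_k,\omega\cup\{l_1,\dots,l_k\})\,\dd l_1\cdots\dd l_k$. In particular $\E|\omega|\leq Atdn/2$.

The next lemma says that long cycles are macroscopic. Its uniformity in the law is what we will need in section \ref{sec:graph}. The proof is modelled on the count of trifurcations by Burton and Keane \cite{BK}, with (G3) in place of amenability.

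\begin{lem}\label{lem:meso}
Set $d\geq3$, $t>0$, $A\geq1$ and $\delta>0$. There are $L$ and $\eta>0$ such that, for large $n$, every $A$-tolerant law on $G_n$ satisfies $\E(Y_L-Y_{\eta n})\leq2\delta$.
\end{lem}
\begin{proof}
Choose $r\geq 1$ with $N_r:=d(d-1)^{r-1}\geq8/\delta$, and $s\in(0,1)$ with $Atsd^{r+2}\leq\delta/8$. The parameters $R$ and $\eta'$ will be chosen below, and $L:=d^{R+1}$. Let $U$ be the set of vertices $x$ such that the loop $\gamma_x$ through $(x,0)$ satisfies $L<|S(\gamma_x)|\leq\eta'n$. By \eqref{eq:traces}, at most $(n+2|\omega|)/(\eta'n)$ loops have a larger trace, so
\[
\E(Y_L-Y_{\eta n})\leq\E|U|/n+\eta(1+Atd)/\eta' .
\]
It is therefore enough to rule out $\E|U|\geq\delta n$, which we now assume.

A \emph{ray from $v$ into $S$} is a non-backtracking walk of length $r$ from $v$ which ends in $S$ and can be continued inside $S$ for $R$ more steps without backtracking. Let $J(v)$ be the number of walks from $v$ that end at some $x\in U$ and are rays into $S(\gamma_x)$. For $x\in U$, the set $S(\gamma_x)$ contains a path of length $R$ starting at $x$, so $x$ is the endpoint of at least $(d-1)^r\geq N_r/2$ such rays. For a uniform vertex $v$ we get $\E J(v)\geq\delta N_r/2$. As $J(v)\leq N_r$, this gives $\Prob(J(v)\geq3)\geq\delta/4$. Let $\mathcal A_v$ be the event that $J(v)\geq3$ and that no link touches the ball $B(v,r)$ during $(1-s,1)$. Then $\sum_v\Prob(\mathcal A_v)\geq\delta n/8$.

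Call $v$ a \emph{hub} if there are three rays from $v$ into the trace of a single loop $\gamma$ with $L<|S(\gamma)|\leq4\eta'n$. On $\mathcal A_v$, take three of the rays. The cycles of their endpoints can be merged by at most two transpositions between these endpoints. The product of these transpositions is also a product of $k\leq8r$ transpositions along edges of $B(v,r)$. Insert the corresponding links, in order, at any times in $(1-s,1)$. The trace of the merged loop contains the old traces and at most $d^{r+1}$ other vertices, so $v$ is now a hub. The inserted links can be recognized in the new configuration, and the number of possible sequences of edges depends only on $d$ and $r$. By \eqref{eq:mecke}, $\Prob(v\text{ is a hub})\geq c\,\Prob(\mathcal A_v)$, where $c>0$ does not depend on $R$ or $\eta'$. The expected number of hubs is thus at least $c\delta n/8$.

For an upper bound, let $\gamma$ be as in the definition of a hub, and let $S^+$ be the set of vertices within distance $r$ of $S(\gamma)$. Lift three rays from a hub $v$ to the universal cover. The median of their three endpoints projects to an $R$-fork of the graph spanned by $S^+$, within distance $r$ of $v$. Given $\epsilon$, choose $\eta'$ so small that (G3) applies to $S^+$. By lemma \ref{lem:fork} and \eqref{eq:traces}, the expected number of hubs is at most
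\[
d^{2r+2}(2\epsilon+3/R)(1+Atd)\,n .
\]
This is a contradiction when $R$ is large and $\epsilon$ is small.
\end{proof}

Times far beyond the transition can now be treated directly. As in \cite{Poudevigne}, the point is that a short cycle spans few edges.

\begin{lem}\label{lem:large}
For $\theta>0$ there are $K_0,c>0$ such that, if $d$ is large and $t\geq K_0/d$, then $\Prob_{\theta,t}(Y_L\leq c)\to0$ for every $L\geq 1$.
\end{lem}
\begin{proof}
Set $A:=e\Theta$ and $K_0:=16A$, and let $d\geq20AK_0$. A link changes $nY_L$ by at most $2L$. So for $0\leq\kappa\leq1/(2L)$, the law proportional to $e^{-\kappa nY_L}\Prob_{\theta,t}$ is $A$-tolerant. We first work under this law, and only count links in the time window $(0,s)$, where $ts=K_0/d$.

Call a loop short if its length is at most $2L$. Let $N_1$ be the number of links used by a loop that is not short, and $N_2$ the number of links used by two different short loops. If a link of the first kind is removed, one of its endpoints is on a loop longer than $L$. If a link of the second kind is removed, both endpoints are on one loop of length at most $4L$. By \eqref{eq:mecke}, and by (G3) with $\epsilon=1$,
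\[
\E N_1\leq AK_0\,n\,\E Y_L,\qquad\E N_2\leq2AK_0\,n/d .
\]
Every other link has both endpoints in the set $S'(\gamma)$ of vertices visited by some short loop $\gamma$ during the window. A loop can only gain a vertex at a link that it shares with another loop, so $\sum_{\gamma\text{ short}}|S'(\gamma)|\leq n+N_1+2N_2$. By \eqref{eq:mecke}, the probability that some particle jumps $k=\lceil\log n\rceil$ times in the window is at most $n(AK_0)^k/k!=o(1)$. Otherwise (G3) applies to every $S'(\gamma)$, and at most $2n+3N_1+5N_2$ edges carry a link.

On the other hand, an edge is at least $ts/A$ times as likely to carry one link as none. It therefore carries a link with probability at least $ts/(2A)=8/d$. Hence
\[
4n\leq2n+3AK_0\,n\,\E Y_L+n/2+o(n),
\]
and $\E Y_L\geq2c:=1/(3AK_0)$ for large $n$, uniformly in $\kappa$. Integrating in $\kappa$ gives $\E_{\theta,t}\,e^{-nY_L/(2L)}\leq e^{-cn/L}$, and Markov's inequality concludes.
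\end{proof}

\section{The cavity recursion}\label{sec:cavity}

From now on $\lambda:=d\,t$ and
\[
f(y):=\frac{e^y-1}{e^y+\theta-1}.
\]
We fix $K>\max(4\theta,K_0)$ such that $Kf'(y)\leq1/4$ for $y\geq K/2$; every large $K$ will do. The constants $C$, and those implicit in $O(\cdot)$, depend only on $\theta$ and $K$, and $d$ is large.

The magnetic field $h\geq0$ is represented by marks. Each point $(x,0)$ is marked independently with probability $1-e^{-h}$, and a configuration gets the weight $\theta^{N^\circ}$, where $N^\circ$ is the number of loops without a mark. We call $\mathbf P_{\lambda,h}$ the resulting law, so that $\mathbf P_{\lambda,0}=\Prob_{\theta,t}$.

In a tree, the effect of a branch on the vertex $u$ to which it is attached is described by the following object.

\begin{defin}
A \emph{pattern} $p$ of size $|p|=k\geq0$ consists of times $0<s_1<\dots<s_k<1$, a permutation $\pi$ of $\{1,\dots,k\}$, and a subset of \emph{flagged} indices. It means that a particle leaving $u$ at time $s_i$ comes back at time $s_{\pi(i)}$, and that it meets a mark on the way if $i$ is flagged. The pattern of size $0$ is written $\emptyset$.
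\end{defin}

Suppose that $u$ carries patterns $p_1,\dots,p_j$, possibly a mark, and links to a neighbour $v$ at times $r_1<\dots<r_k$, all times being distinct. Following the particles that arrive from $v$ until they go back gives a pattern $p$ of size $k$ at $v$. The rest of the circle of $u$ is covered by closed loops, and we let $N^\circ$ be the number of those that meet no mark. Note that $N^\circ\leq1+\sum|p_i|$, and that removing the $k$ links changes $N^\circ$ by at most $k$.

A \emph{message} is a complex measure $\mu$ on non-empty patterns, with absolutely continuous times, such that
\[
\|\mu\|:=|\mu|(|p|=1)+\sqrt d\sum_{k\geq2}(2\Theta)^k|\mu|(|p|=k)<\infty .
\]
Let $a(\mu)$ be the mass of the flagged patterns of size $1$. Let $u_1$ and $u_0$ be the uniform probability measures on the flagged and unflagged patterns of size $1$, and set
\[
\mathbf v:=u_1-u_0/\theta,\qquad g(y):=u_0/\theta+f(y)\mathbf v .
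\]
Given messages $\mu_1,\dots,\mu_j$, define a measure on patterns by
\begin{equation}\label{eq:W}
W:=\sum_{k\geq0}t^k\int_{0<r_1<\dots<r_k<1}\dd r\sum_{\xi\in\{0,1\}}w_\xi\int\theta^{N^\circ}\delta_p\prod_{i=1}^j\Big(\delta_\emptyset+\frac{\mu_i}d\Big)(\dd p_i),
\end{equation}
where $\xi=1$ if $u$ is marked, $w_0=e^{-h}$ and $w_1=1-e^{-h}$. For $j=d-1$, the outgoing message $\Psi=\Psi_{\lambda,h}(\mu_1,\dots,\mu_{d-1})$ is defined by
\[
W=W(\emptyset)\,(\delta_\emptyset+\Psi/d).
\]
We write $\Psi(\mu)$ when all the inputs are equal to $\mu$. For $j=d$, we use the term $k=0$ of \eqref{eq:W}, divided by $W(\emptyset)$, as an expectation. We let $\mathsf M$ be the expectation of the indicator that the loop through $(u,0)$ meets a mark, and $\mathsf Q$ that of $\frac12\sum|p_i|$.

Consider a finite tree with fixed patterns attached to its leaves, and the weight $\theta^{N^\circ}$. By induction, the weighted law of the pattern produced by a branch is proportional to $\delta_\emptyset+\mu/d$, where $\mu$ is obtained by iterating $\Psi$ from the leaves. Then $\mathsf M$ and $\mathsf Q$ are the corresponding expectations at the root. For $\lambda,h\in[0,K]$ and positive inputs, including fixed patterns, the outgoing message lies in the convex set
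\[
\K:=\{\mu\geq0:\ \mu(|p|=k)\leq d(\Theta t)^k/k!\text{ for all }k\geq1\},
\]
on which $\|\mu\|\leq C$.

The first lemma says that $\Psi$ essentially depends on one number.

\begin{lem}\label{lem:meanfield}
There is $\rho=\rho(\theta)>0$ such that the following holds for every $B\geq1$ and large $d$, with constants depending on $\theta$ and $B$. Let $\lambda,h\in\mathbb C$ and $j\in\{d-1,d\}$, and suppose that
\[
|\lambda|,|h|\leq B,\qquad\sum\|\mu_i\|\leq Bd,\qquad\sum\|\mu_i\|^2\leq Bd^{3/2}.
\]
Suppose also that $y:=h+\frac1j\sum a(\mu_i)$ is within distance $\rho$ of $[0,\infty)$. Then $\Psi$, $\mathsf M$ and $\mathsf Q$ are analytic in all their arguments, and
\[
\|\Psi-\lambda g(y)\|=O(d^{-1/2}),\qquad\mathsf M=f(y)+O(d^{-1/2}),\qquad\mathsf Q=O(1).
\]
\end{lem}
\begin{proof}
Both $\theta^{N^\circ}$ and $\theta^{N^\circ}\sum|p_i|$ are at most $\Theta\prod(2\Theta)^{|p_i|}$. So the term $k$ of \eqref{eq:W} has total variation $O(|t|^k/k!)$, and the terms $k\geq2$ of $dW$ together have norm $O(d^{-1/2})$. The inputs with some $|p_i|\geq2$ contribute $O(d^{-1/2}|t|^k/k!)$ to the term $k$, because of the factor $\sqrt d$ in the norm.

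If all $|p_i|\leq1$, the patterns leave the circle of $u$ in one piece. It meets no mark exactly when $\xi=0$ and no pattern is flagged. Let $a_i$ and $b_i$ be the masses under $\mu_i$ of the flagged and unflagged patterns of size $1$, and set
\[
\Pi_0:=e^{-h}\prod(1+b_i/d),\qquad\Pi_1:=\prod(1+(a_i+b_i)/d).
\]
Up to errors $O(d^{-1/2})$, we find $W(\emptyset)=\theta\Pi_0+(\Pi_1-\Pi_0)$, the numerator of $\mathsf M$ is $\Pi_1-\Pi_0$, and the term $k=1$ of $dW$ is $\lambda\Pi_0u_0+\lambda(\Pi_1-\Pi_0)u_1$. By the assumptions, $|\Pi_0|$ is bounded above and below and $\Pi_1/\Pi_0=e^y+O(d^{-1/2})$. It remains to choose $\rho$ so that $e^y+\theta-1$ stays away from $0$.
\end{proof}

Take $\lambda,h\in[0,K]$ and inputs in $\K$. The lemma still applies if one input is moved by $d^{3/4}$ in norm. By Cauchy's estimate, the derivative of $\Psi-\lambda g(y)$ in each input is $O(d^{-5/4})$. For two families of inputs in $\K$ we therefore have
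\begin{equation}\label{eq:lip}
\big\|\Psi-\Psi'-\lambda\big(f(y)-f(y')\big)\mathbf v\big\|\leq\frac{Cd^{-1/4}}{d-1}\sum_i\|\mu_i-\mu_i'\| .
\end{equation}
In the same way, $\mathsf M$ and $\mathsf Q$ are Lipschitz on $\K^d$.

The map $\Psi$ is not a contraction near the transition. It becomes one if we prescribe $y$ instead of $h$.

\begin{lem}\label{lem:surface}
For $(y,\lambda)$ in a complex neighbourhood of $[0,3K]\times[0,4K]$, which does not depend on $d$, the map $\mu\mapsto\Psi_{\lambda,y-a(\mu)}(\mu)$ is a $\frac12$-contraction of the ball $\|\mu-\lambda g(y)\|\leq1$. Let $\mu(y,\lambda)$ be its fixed point, let $H(y,\lambda):=y-a(\mu(y,\lambda))$, and let $M(y,\lambda)$ and $Q(y,\lambda)$ be the values of $\mathsf M$ and $\mathsf Q$ for this message and this field. These functions are analytic, and on the real rectangle
\begin{equation}\label{eq:HM}
\frac{H(y,\lambda)}y=1-\lambda\frac{f(y)}y+O(d^{-1/2}),\qquad\frac{M(y,\lambda)}y=\frac{f(y)}y+O(d^{-1/2}),
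\end{equation}
where the errors are analytic and the same bounds hold for their derivatives of order at most $3$. If $\theta=2$, then $H$ is odd in $y$ near $y=0$.
\end{lem}
\begin{proof}
By lemma \ref{lem:meanfield}, the map is $\lambda g(y)+O(d^{-1/2})$ on the ball of radius $2$, so Cauchy's estimate gives the contraction. The fixed point is a uniform limit of analytic iterates, and it gives $H=y-\lambda f(y)+O(d^{-1/2})$ and $M=f(y)+O(d^{-1/2})$. For $y=0$ the map preserves the messages that carry no flag, and $\lambda g(0)$ is one of them. Hence $H(0,\lambda)=M(0,\lambda)=0$, and \eqref{eq:HM} follows from Cauchy's estimate.

For the symmetry, consider the algebra spanned by $1$ and an idempotent $P$, with $\Tr1=\theta$ and $\Tr P=1$. Give an index the value $P$ if it is flagged and $1$ otherwise, and give the point $(u,0)$ the value $D_h:=e^{-h}+(1-e^{-h})P$. Then \eqref{eq:W} amounts to multiplying the values along trajectories and taking the trace on closed loops. If $\theta=2$, then $\iota:P\mapsto1-P$ is an automorphism that preserves the trace, and $\iota D_h=e^{-h}D_{-h}$. Letting $\iota$ act on every index, we get
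\[
\Psi_{\lambda,-h}(\iota\mu)=\iota\Psi_{\lambda,h}(\mu),\qquad a(\iota\mu)=-a(\mu),\qquad\iota g(y)=g(-y).
\]
The part of size $k$ of $\mu(y,\lambda)$ has total variation $O(d|t|^k/k!)$, and $\iota$ multiplies this by at most $2^k$. So $\iota\mu(y,\lambda)$ lies in the ball around $\lambda g(-y)$, and it must be $\mu(-y,\lambda)$.
\end{proof}

For $\lambda\in(0,K]$ and $h\in[0,K]$, we set
\[
\mathcal Y(\lambda,h):=\{y\in[0,3K]:H(y,\lambda)=h\},\qquad
\Sigma(\lambda,h):=\{(M,Q)(y,\lambda):y\in\mathcal Y(\lambda,h)\}.
\]
We next run the recursion on the graph itself. Given messages $\mu^0_{u\to v}\in\K$ on the directed edges, let
\begin{equation}\label{eq:iteration}
\mu^{R+1}_{u\to v}:=\Psi_{\lambda,h}\big(\mu^R_{w\to u}:w\sim u,\ w\neq v\big).
\end{equation}

\begin{lem}\label{lem:dynamics}
For $\lambda\in(0,K]$, $h\in[0,K]$ and $\delta>0$ there is $R_1$ with the following property. For every $d$-regular graph satisfying (G2) and every choice of $\mu^0$, there are $R\leq R_1$ and $y\in\mathcal Y(\lambda,h)$ such that the average of $\|\mu^R_{u\to v}-\mu(y,\lambda)\|$ over directed edges is at most $\delta$.
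\end{lem}
\begin{proof}
We first show that the messages become nearly constant. Let $\bar\mu^R\in\K$ be their average, $V_R$ the quadratic mean of $\|\mu^R_{u\to v}-\bar\mu^R\|$, and $\alpha(u\to v):=a(\mu^R_{u\to v}-\bar\mu^R)$. Let $\mathcal P\alpha(u\to v)$ be the average of $\alpha(w\to u)$ over $w\neq v$. The operator $\mathcal P$ does not increase the quadratic mean $\|\cdot\|_2$. Comparing $\mu^{R+1}$ with $\Psi(\bar\mu^R)$ in \eqref{eq:lip} gives
\[
V_{R+1}\leq C\|\mathcal P\alpha\|_2+Cd^{-1/4}V_R .
\]
Two messages leaving the same vertex $w$ share all their inputs but one. So, if $\tilde\alpha(w)$ is the average of $\alpha(w\to u)$ over $u$, then \eqref{eq:lip} gives $\|\alpha-\tilde\alpha\|_2\leq CV_{R-1}/d$. The function $\tilde\alpha$ has mean zero, and
\[
(d-1)\mathcal P\tilde\alpha(u\to v)=\sum_{w\sim u}\tilde\alpha(w)-\tilde\alpha(v).
\]
By (G2), $\|\mathcal P\tilde\alpha\|_2\leq Cd^{-1/2}V_R$. Thus $V_{R+1}\leq Cd^{-1/4}(V_R+V_{R-1})$, and $V_R\leq C2^{-R}$.

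We now study an orbit $\nu_{i+1}=\Psi(\nu_i)$ in $\K$. Set $z_i:=\nu_{i+1}-\nu_i$. By \eqref{eq:lip} and the mean value theorem, for some $y_i\in[0,C]$,
\[
z_{i+1}=\lambda f'(y_i)\,a(z_i)\,\mathbf v+O(d^{-1/4}\|z_i\|).
\]
We claim that $\sum\|z_i\|\leq Cd^{1/8}$. If $\lambda$ is below a small constant, then $\|z_{i+1}\|\leq\|z_i\|/2$ and this is clear. Otherwise $\lambda f'(y_i)\geq1/C$. As long as $|a(z_i)|<d^{-1/8}\|z_i\|$, we again have $\|z_{i+1}\|\leq\|z_i\|/2$. Once $|a(z_i)|\geq d^{-1/8}\|z_i\|$, the same holds for $z_{i+1}$, and $a(z_{i+1})$ has the sign of $a(z_i)$, because $a(\mathbf v)=1$. The sum of the $a(z_i)$ telescopes and is bounded, which proves the claim.

So for $\delta'>0$ there is $I$, independent of the orbit, such that $\|\Psi(\nu_i)-\nu_i\|\leq\delta'$ for some $i\leq I$. Set $y:=h+a(\nu_i)$, which lies in $[0,3K]$. The contraction of lemma \ref{lem:surface} gives $\|\nu_i-\mu(y,\lambda)\|\leq2\delta'$, hence $|H(y,\lambda)-h|\leq2\delta'$. By compactness, $y$ is arbitrarily close to $\mathcal Y(\lambda,h)$ when $\delta'$ is small. Finally take $\nu_0=\bar\mu^{R_0}$. By \eqref{eq:lip}, the average distance from $\mu^{R_0+i}$ to $\nu_i$ is at most $C^IV_{R_0}$, which is small for large $R_0$.
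\end{proof}

\section{From the recursion to the cycles}\label{sec:graph}

Let $\hat q:=|\omega|/n$, and let $\hat m$ be the proportion of vertices $x$ such that the loop through $(x,0)$ has a mark. A \emph{$\kappa$-tilt} of $\mathbf P_{\lambda,h}$, with $\kappa\leq1$, is a law proportional to $e^{T(\omega)}\mathbf P_{\lambda,h}$, where one link changes $T$ by at most $\kappa$. Its marginal on links is $e\Theta$-tolerant.

Summing over the marks gives a loop of length $\ell$ the weight $1+(\theta-1)e^{-h\ell}$. Two consequences will be used. First, the marginal on links of $\mathbf P_{\lambda,h}$ has a density between $e^{-2\Theta hn}$ and $e^{2\Theta hn}$ with respect to $\mathbf P_{\lambda,0}$. Second, under any tilt and given $\omega$, a loop of length $\ell$ has a mark with probability at most $\Theta h\ell$, and $j$ given points $(x,0)$ on one loop are all unmarked with probability at most $\Theta e^{-hj}$. With lemma \ref{lem:meso}, this shows that for every $\delta>0$, all large $L$ and every fixed $h>0$, uniformly over tilts,
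\begin{equation}\label{eq:marklong}
\limsup_n\E|\hat m-Y_L|\leq\delta+\Theta hL .
\end{equation}

We measure distances in $\mathbb R^2$ with the $\ell^1$ norm. In the next lemma, it is important that $\kappa$ does not depend on how small $h'$ is.

\begin{lem}\label{lem:local}
For $\lambda\in(0,K]$, $h\in[0,K]$ and $\delta>0$ there is $\kappa>0$ such that, for every $h'>0$ with $|h'-h|\leq\kappa$ and every sequence of $\kappa$-tilts of $\mathbf P_{\lambda,h'}$,
\[
\limsup_n\E\dist\big((\hat m,\hat q),\Sigma(\lambda,h)\big)\leq\delta .
\]
\end{lem}
\begin{proof}
In this proof the constants may depend on $d$. Fix a large $D$. For neighbours $z$ and $w$ such that $B(z,D)$ is a tree, we read a pattern $p_{w\to z}$ from the configuration. Its times are those of the links on $\{z,w\}$. Follow the particle that leaves $z$ by the $i$-th of them until it returns to $z$, meets a mark, or reaches distance $D$ from $z$. In the first case the time of return defines $\pi(i)$. In the other two cases we flag $i$, and we complete $\pi$ increasingly on the flagged indices. If $B(z,D)$ is not a tree, set $p_{w\to z}=\emptyset$. Let $\mu^0_{z\to v}\in\K$ be the outgoing message, with field $h$, for the fixed patterns $p_{w\to z}$, $w\neq v$. Define $\mu^R$ by \eqref{eq:iteration}, and let $\mathsf M^R_o$ and $\mathsf Q^R_o$ be computed from the messages $\mu^R_{u\to o}$, $u\sim o$.

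By lemma \ref{lem:dynamics} there is $R_1$, independent of $D$, such that in every configuration the average over $o$ of $(\mathsf M^R_o,\mathsf Q^R_o)$ is within $\delta/2$ of $\Sigma(\lambda,h)$ for some $R\leq R_1$. So it is enough to show that, for each fixed $R$, this average is close to $(\hat m,\hat q)$ in $L^1$ when $\kappa$ is small, $D$ is large depending on $h'$, and $n\to\infty$.

By (G1) we may consider only vertices $o$ for which $B(o,R+D+2)$ is a tree. Call \emph{inside} the links on edges of $B(o,R+1)$ and the marks on its vertices, and let $\mathcal F_o$ be generated by all the others. Let $\mathcal B_o\in\mathcal F_o$ be the event that one of the patterns attached to the leaves of this ball has an index that was flagged for reaching distance $D$. We claim that $\Prob(\mathcal B_o)\to0$ as $D\to\infty$, uniformly in $o$, $n$ and the tilt. On $\mathcal B_o$, either the particle passes through $j$ unmarked points $(x,0)$, or it crosses the $D$ edges of a geodesic before its $j$-th passage at time $0$. By \eqref{eq:mecke},
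\[
\Prob(\mathcal B_o)\leq C_R\big(e^{-h'j}+(e\Theta\lambda j)^D/D!\big),
\]
and the claim follows by choosing $j$, then $D$.

Let $\Gamma_o$ be the law of the inside in the tree $B(o,R+1)$, with these patterns at the leaves and field $h$. Let $I_o$ be the indicator that, in this system, the loop through $(o,0)$ meets a mark or a flag. Let $k_o$ be half the number of links at $o$. Then $\Gamma_o(I_o)=\mathsf M_o^R$ and $\Gamma_o(k_o)=\mathsf Q_o^R$. Outside $\mathcal B_o$, every flagged trajectory really meets a mark before it can return to the ball. So, whatever the inside is, the unmarked loops that meet the ball are the same in this system as in $G_n$. It follows that $I_o$ is the true indicator, and that the conditional law given $\mathcal F_o$ differs from $\Gamma_o$ only through the tilt and the change from $h$ to $h'$.

Let $\Delta_o$ be $I_o-\mathsf M_o^R$ or $k_o-\mathsf Q_o^R$. The tilt multiplies the weight of an inside with $k$ links by a factor in $[e^{-\kappa k},e^{\kappa k}]$, up to normalization. Each link or mark changes $\theta^{N^\circ}$ by a factor at most $\Theta$. Hence $|\E(\Delta_o\mid\mathcal F_o)|\leq C_R\kappa$ outside $\mathcal B_o$, with $C_R$ independent of $D$ and $h'$. For all but a bounded number of $o'$, the variable $\Delta_{o'}$ is $\mathcal F_o$-measurable. These variables have bounded fourth moments, so
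\[
\limsup_n\E\Big(\frac1n\sum_o\Delta_o\Big)^2\leq C_R\kappa+C\limsup_n\max_o\Prob(\mathcal B_o)^{1/2}.
\]
The average of the $k_o$ is $\hat q$. The average of the $I_o$ differs from $\hat m$ by at most the average of the $1_{\mathcal B_o}$, up to $o(1)$. This completes the proof.
\end{proof}

With $h'=h$ and no tilt, we get that for $h\in(0,K]$,
\begin{equation}\label{eq:field}
\dist\big((\hat m,\hat q),\Sigma(\lambda,h)\big)\to0\quad\text{in }L^1(\mathbf P_{\lambda,h}).
\end{equation}
The tilts allow us to obtain the corresponding statement without a field.

\begin{lem}\label{lem:zero}
For $\lambda\in(0,K]$, $\delta>0$ and all large $L$,
\[
\mathbf P_{\lambda,0}\Big(\dist\big((Y_L,\hat q),\Sigma(\lambda,0)\big)\geq\delta\Big)\xrightarrow[n\to\infty]{}0 .
\]
\end{lem}
\begin{proof}
Take $L$ as in \eqref{eq:marklong} and $\kappa$ as in lemma \ref{lem:local} with $h=0$, both for $\delta/10$. Let $F$ be the minimum of $\delta$ and the distance in the statement, and let $\kappa':=\kappa/(2L+1)$. Then $T=\kappa'nF$ defines a $\kappa$-tilt $\tilde\Prob$ of $\mathbf P_{\lambda,h'}$. For small $h'>0$, the two results just quoted give $\limsup_n\tilde\E F\leq3\delta/10$.

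Suppose that $\mathbf P_{\lambda,0}(F=\delta)\geq c>0$ along a subsequence. By the bounds on the density,
\[
\tilde\Prob(F\leq\delta/2)\leq c^{-1}\exp\big(4\Theta h'n-\kappa'n\delta/2\big).
\]
This tends to $0$ if $h'$ is small, which is a contradiction.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

It remains to find which point of $\Sigma(\lambda,0)$ is selected. Let $e^{np_n(\lambda,h)}$ be the normalizing constant of $\mathbf P_{\lambda,h}$ multiplied by $e^{\lambda n/2}$. Then $p_n(0,h)=\log(1+(\theta-1)e^{-h})$ and
\begin{equation}\label{eq:derivatives}
\lambda\,\partial_\lambda p_n=\mathbf E_{\lambda,h}\,\hat q,\qquad\partial_hp_n=-\big(1-\tfrac1\theta\big)\big(1-\mathbf E_{\lambda,h}\,\hat m\big).
\end{equation}
The $p_n$ are uniformly Lipschitz and convex in $\log\lambda$. If $\theta>1$ they are also convex in $h$, so $\mathbf E_{\lambda,h}\,\hat m$ is nondecreasing in $h$. We have $\mathbf E_{\lambda,0}\,e^{s|\omega|}=e^{np_n(\lambda e^s,0)-np_n(\lambda,0)}$. So, if $p_n(\cdot,0)$ tends to a function $p$ that is differentiable at $\lambda$, then $\hat q\to\lambda p'(\lambda)$ under $\mathbf P_{\lambda,0}$, and fixed deviations have exponentially small probability.

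\begin{lem}\label{lem:maxwell}
There is an analytic function $\Phi(y,\lambda)$ on $[0,3K]\times[0,4K]$ such that $\Phi(y,0)=\log(1+(\theta-1)e^{-y})$ and
\begin{equation}\label{eq:Phi}
\dd\Phi=\frac Q\lambda\,\dd\lambda-\big(1-\tfrac1\theta\big)(1-M)\,\dd H .
\end{equation}
Moreover,
\begin{equation}\label{eq:maxwell}
\partial_yQ=\big(1-\tfrac1\theta\big)\lambda\big(f(y)f'(y)+O(d^{-1/2}y)\big).
\end{equation}
In particular, for $\lambda>0$, $Q$ is strictly increasing in $y$ if $\theta>1$ and strictly decreasing if $\theta<1$.
\end{lem}
\begin{proof}
The right-hand side of \eqref{eq:Phi} is analytic, since $Q(y,0)=0$. For small $\lambda$ we have $\partial_yH\geq1/2$, so $\mathcal Y(\lambda,h)$ is a single point. By \eqref{eq:field} and \eqref{eq:derivatives}, $p_n$ then converges to a primitive of this form in the region $0<H<K$. The form is thus closed on an open set, hence everywhere. The value of $\Phi(y,0)$ is consistent with $H(y,0)=y$ and $M(y,0)=f(y)$. Closedness means that
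\[
\partial_yQ=\big(1-\tfrac1\theta\big)\lambda\,(\partial_\lambda M\,\partial_yH-\partial_yM\,\partial_\lambda H).
\]
By \eqref{eq:HM}, $\partial_\lambda M$ and $\partial_\lambda H+f(y)$ are $O(d^{-1/2}y)$, which gives \eqref{eq:maxwell}.
\end{proof}

\begin{lem}\label{lem:branches}
There is an analytic function $\Lambda$ on $[0,3K]$, with $\Lambda''>0$ and $\Lambda(3K)>K$, such that $H(y,\lambda)$ equals $y(\Lambda(y)-\lambda)$ times a positive analytic function. The derivative $\Lambda'(0)$ is positive if $\theta<2$, zero if $\theta=2$ and negative if $\theta>2$.
\end{lem}
\begin{proof}
By \eqref{eq:HM}, $H/y$ has a negative derivative in $\lambda$ and changes sign on $[0,4K]$. Its zero $\Lambda(y)$ is analytic and is $O(d^{-1/2})$-close, with two derivatives, to
\[
\frac y{f(y)}=\Big(1-\frac\theta2\Big)y+\theta\,\frac y2\coth\frac y2 .
\]
This function is at least $y$, has a positive second derivative, and has slope $1-\theta/2$ at $0$. For $\theta=2$, $\Lambda$ is even near $0$ by lemma \ref{lem:surface}.
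\end{proof}

Let $\lambda_s:=\min\Lambda$. For $\lambda\in[\lambda_s,K]$, let $y_+(\lambda)$ be the largest solution of $\Lambda(y)=\lambda$. It is continuous, and analytic for $\lambda>\lambda_s$. We can now define the critical point $t_c:=\lambda_c/d$.

If $\theta\leq2$, we set $\lambda_c:=\Lambda(0)=\lambda_s$. If $\theta>2$, we consider
\[
G(\lambda):=\Phi(y_+(\lambda),\lambda)-\Phi(0,\lambda)=-\big(1-\tfrac1\theta\big)\int_0^{y_+(\lambda)}H\,\partial_yM\,\dd y ,
\]
where we integrated \eqref{eq:Phi} by parts. Since $\lambda G'(\lambda)=Q(y_+,\lambda)-Q(0,\lambda)$, the function $G$ is strictly increasing. Since $\partial_yM>0$, the sign of $H$ gives $G(\lambda_s)<0<G(\Lambda(0))$. We let $\lambda_c\in(\lambda_s,\Lambda(0))$ be the zero of $G$. In both cases, set
\[
y_*(\lambda):=0\text{ for }\lambda\leq\lambda_c,\qquad y_*(\lambda):=y_+(\lambda)\text{ for }\lambda>\lambda_c .
\]

\begin{lem}\label{lem:pressure}
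For $\lambda\in[0,K]$, $p_n(\lambda,0)\to\Phi(y_*(\lambda),\lambda)$.
\end{lem}
\begin{proof}
Suppose first that $\theta\leq2$, so that $\Lambda$ is increasing. For $h>0$, every $y\in\mathcal Y(\lambda,h)$ has $y>0$ and $\Lambda(y)>\lambda$, so $y>y_*(\lambda)$. Hence $\mathcal Y(\lambda,h)$ shrinks to $y_*(\lambda)$ as $h\downarrow0$. Integrate \eqref{eq:derivatives} in $\lambda$, use \eqref{eq:field}, and let $h\downarrow0$. This gives
\[
\lim_np_n(\lambda,0)=\log\theta+\int_0^\lambda Q(y_*(s),s)\frac{\dd s}s=\Phi(y_*(\lambda),\lambda).
\]

Suppose now that $\theta>2$. We begin with $\lambda=K$. Follow the path on which $\lambda$ goes from $0$ to $K$ with $h=K$, and then $h$ decreases towards $0$ with $\lambda=K$. Along it, every $y\in\mathcal Y(\lambda,h)$ is at least $K/2$. On the first part this is because $H\leq y+O(d^{-1/2})$, and on the second because $\Lambda<K$ on $[0,K/2]$. Our choice of $K$ gives $\partial_yH\geq1/2$ for $y\geq K/2$, so $\mathcal Y(\lambda,h)$ is a single point, which moves smoothly. By \eqref{eq:field}, \eqref{eq:derivatives} and \eqref{eq:Phi}, we get $p_n(K,0)\to\Phi(y_+(K),K)$.

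Next, pass to a subsequence along which $p_n(\cdot,0)$ has a limit $p$. The function $q(\lambda):=\lambda p'(\lambda)$ is defined off a countable set and is nondecreasing. Where it is defined, lemma \ref{lem:zero} shows that $q(\lambda)=Q(y,\lambda)$ for some $y\in\mathcal Y(\lambda,0)$. The candidates are $0$, $y_+(\lambda)$ and, if $\lambda_s<\lambda<\Lambda(0)$, a third solution $y_-$ with $\Lambda'(y_-)<0$.

We rule out $y_-$. We have $\partial_yH(y_-,\lambda)<0$, so for small $h>0$ exactly one point $y_-(h)$ of $\mathcal Y(\lambda,h)$ is near $y_-$, and it is strictly decreasing in $h$. If $q(\lambda)=Q(y_-,\lambda)$, then the exponential concentration and the bounds on the density show that $\hat q$ stays near this value under $\mathbf P_{\lambda,h}$ for all small $h$. As $Q$ is injective in $y$, \eqref{eq:field} forces $\mathbf E_{\lambda,h}\,\hat m\to M(y_-(h),\lambda)$. This limit is strictly decreasing in $h$, which is impossible.

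So $q$ follows one of the two continuous functions $Q(0,\lambda)<Q(y_+(\lambda),\lambda)$, and only the first is available below $\lambda_s$. Being nondecreasing, it cannot switch from the second to the first. Using the values of $p$ at $0$ and $K$, we find $\lambda_1\in[\lambda_s,K]$ such that $p(\lambda)=\Phi(0,\lambda)$ on $[0,\lambda_1]$ and $p(\lambda)=\Phi(y_+(\lambda),\lambda)$ on $[\lambda_1,K]$. Then $G(\lambda_1)=0$, so $\lambda_1=\lambda_c$ for every subsequence.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:order}]
Increasing $K$ only strengthens the statement. By lemma \ref{lem:pressure}, $\varphi(t)=\Phi(y_*(\lambda),\lambda)-\lambda/2$. We set
\[
m(t):=M(y_*(\lambda),\lambda).
\]
Both functions are analytic away from $t_c$. By lemma \ref{lem:meso}, it is enough to prove the first limit in \eqref{eq:density}.

If $\theta\leq2$ and $\lambda\leq\lambda_c$, then $\mathcal Y(\lambda,0)=\{0\}$ and this limit is lemma \ref{lem:zero}. If $\theta\neq1$ and $\lambda\neq\lambda_c$, then lemma \ref{lem:pressure} gives $\hat q\to Q(y_*(\lambda),\lambda)$ in probability. As $Q$ is injective in $y$, this identifies the point of $\Sigma(\lambda,0)$ in lemma \ref{lem:zero}. If $\theta=1$, the marks do not change the law of the links, and the limit follows from \eqref{eq:marklong} and \eqref{eq:field} by letting $h\downarrow0$.

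By lemma \ref{lem:branches}, as $\lambda\downarrow\lambda_c$,
\[
y_+\sim\frac{\lambda-\lambda_c}{\Lambda'(0)}\ \text{ if }\theta<2,\qquad
y_+\sim\Big(\frac{2(\lambda-\lambda_c)}{\Lambda''(0)}\Big)^{1/2}\text{ if }\theta=2,
\]
while $y_+(\lambda_c)>0$ if $\theta>2$. Since $M/y$ is positive and continuous, this proves (i), (ii) and (iii). The statements about $\varphi'$ follow from $t\varphi'(t)=Q(y_*(\lambda),\lambda)-\lambda/2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:sharp}]
For $t<K/d$ both statements follow from theorem \ref{theo:order}. For $t\geq K/d$, statement (ii) follows from lemmas \ref{lem:large} and \ref{lem:meso}.

Let $d\to\infty$. If $\theta\leq2$, then $\lambda_c=\Lambda(0)\to\theta$. If $\theta>2$, then by \eqref{eq:HM} any limit point $\lambda$ of $\lambda_c$ satisfies
\[
\int_0^{z}\big(y-\lambda f(y)\big)f'(y)\,\dd y=0,
\]
where $z$ is the largest solution of $z/f(z)=\lambda$. The left-hand side is strictly decreasing in $\lambda$. The graph of $f$ is symmetric about its point of abscissa $y_0=\log(\theta-1)$. The integral therefore vanishes for $\lambda=y_0/f(y_0)=2\frac{\theta-1}{\theta-2}\log(\theta-1)$, with $z=2y_0$.
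\end{proof}

\begin{proof}[Proof of theorem \ref{theo:quantum}]
In T\'oth's representation \cite{Toth}, a cycle of length $\ell$ has the weight $2\cosh(h\ell/2)=e^{h\ell/2}(1+e^{-h\ell})$. Writing $\ell_i$ for the lengths of the cycles, this gives
\[
\tfrac2n\langle S^3\rangle_{t,h}=\mathbf E_{\lambda,h}\,\hat m,\qquad\langle\mathbf S\cdot\mathbf S\rangle_{t,0}=\tfrac34\,\E_{2,t}\sum_i\ell_i^2 .
\]
As $\eta Y_{\eta n}\leq n^{-2}\sum\ell_i^2\leq Y_L+L/n$, the statement on long-range order follows from theorem \ref{theo:order}.

For $h>0$, the set $\mathcal Y(\lambda,h)$ is a single point. We already know this when $\lambda$ is below a small constant. Otherwise we use that $H/y$ is even near $0$, so that by \eqref{eq:HM}
\[
\partial_y(H/y)=-\lambda\big(f(y)/y\big)'+O(d^{-1/2}y)\geq y/C .
\]
Thus $H$ is strictly increasing where it is positive. By \eqref{eq:field}, $m(t,h)=M(y,\lambda)$, where $H(y,\lambda)=h$, and this tends to $m(t)$ as $h\downarrow0$.

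By lemma \ref{lem:branches}, $H(y,\lambda_c)$ is equivalent to a positive multiple of $y^3$ as $y\downarrow0$, and $\partial_yH(0,\lambda)$ is equivalent to a positive multiple of $\lambda_c-\lambda$ as $\lambda\uparrow\lambda_c$. Since $\partial_yM>0$, the two asymptotics follow. Finally, the derivative of $Q(y_*(\lambda),\lambda)$ jumps at $\lambda_c$ by $\partial_y^2Q(0,\lambda_c)/\Lambda''(0)$, which is positive by \eqref{eq:maxwell}.
\end{proof}

\end{document}
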